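# Exceptional characters and trivial source characters in blocks with abelian defect groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the theory of exceptional characters from cyclic defect groups to arbitrary abelian defect groups, for all primes $p>(e+1)^2$, where $e$ is the inertial index. Every such block of every finite group carries a canonical Deligne–Lusztig induction. Its characters have a Jordan decomposition, and its unipotent characters, at most $e$ in number, form a basic set. We deduce a closed formula for the exceptional constituents of all its trivial source characters. The classification of finite simple groups is not used.

## 1. Introduction

Let $G$ be a finite group, let $p$ be a prime, and let $B$ be a $p$-block of $G$ with abelian defect group $D$ and inertial quotient $E$. If $D$ is cyclic, the work of Brauer and Dade [Da] divides $\operatorname{Irr}(B)$ into $|E|$ non-exceptional characters and a family of exceptional characters, indexed by the $E$-orbits of non-trivial characters of $D$. Koshitani and Lassueur [KL] use this division to compute the characters of the trivial source $B$-modules. The non-exceptional constituents can be read off the Brauer tree, and their work goes into recovering the exceptional ones from local data. For non-cyclic $D$, even the division has not been available in general.

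**Problem A.** *Given a block with abelian defect groups, separate its exceptional characters from a bounded set of non-exceptional ones, and describe the exceptional constituents of its trivial source characters.*

The first half would follow from Broué's isotypy conjecture [Bro]. This has been proved for particular groups [BMM, FH] and for particular inertial quotients [Us, PU, Wa]. Recent progress also restricts $E$ or its action [HZZ, ZZ]. When $E$ acts freely on $D\setminus\{1\}$, exceptional characters are supplied by the coherence arguments of Brauer, Suzuki and Feit [Fe]. We know of no such result for arbitrary $E$. The second half has been treated for cyclic [KL] and Klein four [BL] defect groups.

We solve Problem A for all $G$, all abelian $D$ and all $E$, under the single hypothesis
$$p>(|E|+1)^2. \tag{H}$$
In particular, for a given inertial index only finitely many primes are excluded. The answer has the form familiar from finite reductive groups, with centralisers of subgroups of $D$ in the role of Levi subgroups.

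1. There is a unique system of induction maps between the blocks of these centralisers which is integral, transitive, equivariant, compatible with generalised decomposition maps, and satisfies the Mackey formula (Theorem 3.1).
2. The irreducible characters of $B$ are, up to sign, the characters $R_Q(\lambda*\psi)$. Here $\lambda\in\operatorname{Irr}(D)$, the group $Q$ consists of the fixed points in $D$ of the stabiliser $E_\lambda$, and $\psi$ is a *unipotent* character of $C_G(Q)$ (Theorem 3.2). Those with $\lambda\ne1$ are the *exceptional* characters.
3. The unipotent characters of $B$ form a basic set of at most $|E|$ characters (Corollary 6.2). So the conjecture that every block has a basic set of ordinary characters (see [GH]) holds for these blocks. For given $D$ and $E$, the number of isotypy classes of blocks is bounded in terms of $|E|$ alone (Corollary 6.3).
4. The multiplicity of each exceptional character in each trivial source character is given by a closed formula in the unipotent constituents of the Brauer quotients (Theorem 7.1).

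We do not remove (H), and we do not parametrise the unipotent characters themselves. Broué's conjecture is therefore reduced to a question about them, but is not proved. Likewise, the unipotent constituents of trivial source characters are an input to Theorem 7.1.

Building isometries by descending induction over subgroups of $D$ is the method of Puig and Usami [PU]. Their induction needs an isometry with the Brauer correspondent at every stage, and this is what restricts $E$. Ours carries the Mackey formula instead, so the unipotent characters never have to be identified. The norm estimate in Step 2 is modelled on Feit's coherence argument, and the shape of the statements comes from [DL] and [BMM].

The paper is organised as follows. Section 2 fixes notation. Section 3 states the two structure theorems and derives some formal consequences. Sections 4, 5 and 6 prove them in three steps. Section 7 treats trivial source modules.

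## 2. Notation and quoted results

### 2.1. General notation

Characters are complex valued, and $\langle\ ,\ \rangle$ is the usual Hermitian scalar product. Blocks and Brauer characters are taken with respect to a fixed maximal ideal above $p$ in the ring of algebraic integers. For a block $b$, we write $\operatorname{CF}(b)$ for the complex span of $\operatorname{Irr}(b)$, and $l(b)$ for the number of irreducible Brauer characters. For a class function $\phi$, the function $\phi^\circ$ agrees with $\phi$ on $p$-regular elements and vanishes elsewhere. Brauer characters are extended by zero in the same way. We put $\widehat D=\operatorname{Irr}(D)$, and $\mu$ denotes the Möbius function of the lattice of subgroups of $D$.

### 2.2. Blocks with abelian defect groups

Fix a maximal Brauer pair $(D,B_D)$ of $B$. Then $E=N_G(D,B_D)/C_G(D)$ is a $p'$-group of automorphisms of $D$ which controls fusion. For $S\le D$, let $(S,B_S)\le(D,B_D)$ be the corresponding Brauer pair, and put
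$$G_S=C_G(S),\qquad E_S=C_E(S),\qquad Su=S\langle u\rangle\quad(u\in D).$$
Thus $B_1=B$, and $B_S$ is a block of $G_S$ with defect group $D$ and inertial quotient $E_S$. Each $w\in E$ induces an isometry $\phi\mapsto{}^w\phi$ from $\operatorname{CF}(B_S)$ to $\operatorname{CF}(B_{{}^wS})$. It is the identity if $w\in E_S$.

Put $\overline S=C_D(E_S)$, so that $E_{\overline S}=E_S$. We call $S$ *closed* if $S=\overline S$.

**Lemma 2.1.** *Let $S\le D$ and $X=\operatorname{Irr}(D/S)$.*

*(a) Let $H$ be the stabiliser in $E_S$ of $\lambda\in\widehat D$, and let $Q=C_D(H)$. Then $Q$ is closed, $Q\ge S$ and $E_Q=H$. If $1\ne\lambda\in X$, then $Q>S$.*

*(b) The $E_S$-sets $D/S$ and $X$ are isomorphic, and the stabiliser of $uS$ is $E_{Su}$.*

*(c) If $|E|<p$ and $Q>S$ is closed, then at least $p-1$ non-trivial elements of $X$ have stabiliser $E_Q$ in $E_S$.*

*Proof.* For every $H\le E_S$, coprime action gives $D=C_D(H)\times[D,H]$. Hence $(D/S)^H=C_D(H)/S$, and restriction identifies $X^H$ with the dual of this group. So each subgroup has equally many fixed points on the two sets, and (b) follows.

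In (a) we have $H\le E_Q\le E_S$ and $C_D(E_Q)=Q$. So $[D,E_Q]=[D,H]\le\ker\lambda$, whence $E_Q=H$. If $1\neq\lambda\in X$, then $X^H\ne1$, so $Q>S$.

In (c), consider the elements of the non-trivial $p$-group $X^{E_Q}$ which are trivial or have a larger stabiliser. They lie in a union of at most $|E|$ proper subgroups, and fewer than $p$ proper subgroups cannot cover a $p$-group. So some $\lambda\ne1$ has stabiliser $E_Q$, and so do $\lambda^2,\dots,\lambda^{p-1}$. ∎

### 2.3. Generalised decomposition maps

Let $\mathcal C_S\subseteq\operatorname{CF}(B_S)$ be the span of the Brauer characters of $B_S$. Let $u\in D$ and $\phi\in\operatorname{CF}(B_S)$. We define $d^u\phi\in\mathcal C_{Su}$ to be the $B_{Su}$-component of the function on $G_{Su}$ which sends a $p$-regular element $y$ to $\phi(uy)$ and vanishes elsewhere. In particular, $d^1\phi=\phi^\circ$. For $T\ge S$, we write $\phi|_T$ for the $B_T$-component of the restriction of $\phi$ to $G_T$.

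We use the following standard facts; see [Li] or [Sa, Chapter 1]. The first two are forms of Brauer's second main theorem.

**(Q1)** The map $\phi\mapsto(d^u\phi)_{u\in D}$ is a bijection from $\operatorname{CF}(B_S)$ onto the set of families $(\phi_u)$ with $\phi_u\in\mathcal C_{Su}$ and $\phi_{{}^wu}={}^w\phi_u$ for all $w\in E_S$. Moreover,
$$|E_S|\,\langle\phi,\phi'\rangle=\sum_{u\in D}|E_{Su}|\,\langle d^u\phi,d^u\phi'\rangle .$$

**(Q2)** For $T\ge S$, we have $d^u(\phi|_T)=d^u(\phi|_{Tu})$.

**(Q3)** If $\phi$ is a generalised character, then $d^u\phi$ is a combination of Brauer characters with algebraic integer coefficients. The $\chi^\circ$ with $\chi\in\operatorname{Irr}(B_S)$ span the group of generalised Brauer characters of $B_S$. The scalar product of two Brauer characters of $B_S$ lies in $|D|^{-1}\mathbb Z$.

**(Q4)** We have $d^u\chi\ne0$ for all $\chi\in\operatorname{Irr}(B_S)$ and all $u\in D$, because all subsections are major [Bra].

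**(Q5)** Let $\lambda\in\widehat D$ be fixed by $E_S$, and define $\lambda*\phi$ by $d^u(\lambda*\phi)=\lambda(u)\,d^u\phi$. Then $\phi\mapsto\lambda*\phi$ permutes $\operatorname{Irr}(B_S)$ [BP].

**(Q6)** We have $l(B_D)=1$ and $\operatorname{Irr}(B_D)=\{\lambda*\theta\mid\lambda\in\widehat D\}$, where $\theta$ is the unique character of $B_D$ with $D$ in its kernel.

### 2.4. Trivial source modules

Let $U$ be a trivial source module in $B$, and let $\chi_U$ be the character of its trivial source lift. The $B_S$-component of the Brauer quotient $U(S)$ is a $p$-permutation module for $G_S$. We write $\chi_{U,S}$ for the character of its $p$-permutation lift, so that $\chi_{U,1}=\chi_U$. For a $p$-permutation module $V$, the value $\chi_V(uy)$ is the Brauer character of $V(\langle u\rangle)$ at $y$ (see [Li]). Transitivity of the Brauer construction therefore gives
$$d^u\chi_{U,S}=\chi_{U,Su}^{\circ}. \tag{2.1}$$

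## 3. Deligne–Lusztig induction in blocks: general results

From now on we assume (H).

**Theorem 3.1.** *There is a unique family of linear maps*
$$R^S_Q:\operatorname{CF}(B_Q)\longrightarrow\operatorname{CF}(B_S)\qquad(S\le Q\le D),$$
*with adjoints ${}^*R^S_Q$, having the following properties.*

*(A1) Each $R^S_Q$ sends generalised characters to generalised characters.*

*(A2) We have $R^S_S=\mathrm{id}$, $R^S_QR^Q_T=R^S_T$, and ${}^w(R^S_Q\phi)=R^{{}^wS}_{{}^wQ}({}^w\phi)$ for $w\in E$.*

*(A3) We have $d^u\circ{}^*R^S_Q={}^*R^{Su}_{Qu}\circ d^u$ for all $u\in D$.*

*(A4) (Mackey formula.) Let $Q,Q'\ge S$, $\phi\in\operatorname{CF}(B_Q)$ and $\phi'\in\operatorname{CF}(B_{Q'})$. Then $\langle R^S_Q\phi,R^S_{Q'}\phi'\rangle=[\phi,\phi']_S$, where, with $T_w=({}^wQ)Q'$,*
$$[\phi,\phi']_S=\sum_{w\in E_{Q'}\backslash E_S/E_Q}\big\langle{}^*R^{{}^wQ}_{T_w}({}^w\phi),\ {}^*R^{Q'}_{T_w}\phi'\big\rangle .$$

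Since $E_{T_w}={}^wE_Q\cap E_{Q'}$, we may also write
$$[\phi,\phi']_S=\frac1{|E_Q||E_{Q'}|}\sum_{w\in E_S}|E_{T_w}|\,\big\langle{}^*R^{{}^wQ}_{T_w}({}^w\phi),\ {}^*R^{Q'}_{T_w}\phi'\big\rangle. \tag{3.1}$$
If $Q,Q'>S$, this expression involves only maps whose upper index has order greater than $|S|$.

**Theorem 3.2 (Jordan decomposition).** *There are sets $\mathcal U_S\subseteq\operatorname{Irr}(B_S)$ of characters with $S$ in their kernel, satisfying ${}^w\mathcal U_S=\mathcal U_{{}^wS}$ for $w\in E$, with the following properties.*

*(B1) We have $R^S_Q(\mathbb Z\mathcal U_Q)\subseteq\mathbb Z\mathcal U_S$.*

*(B2) For $\lambda\in\widehat D$, put $Q_\lambda=C_D(\operatorname{Stab}_{E_S}(\lambda))$. For $\psi\in\mathcal U_{Q_\lambda}$, we have*
$$R^S_{Q_\lambda}(\lambda*\psi)\in\pm\operatorname{Irr}(B_S).$$
*After forgetting signs, this gives a bijection from the $E_S$-orbits of pairs $(\lambda,\psi)$ onto $\operatorname{Irr}(B_S)$. The pairs with $\lambda=1$ correspond to $\mathcal U_S$.*

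*(B3) The $\psi^\circ$ with $\psi\in\mathcal U_S$ form a $\mathbb Z$-basis of the group of generalised Brauer characters of $B_S$.*

We call the elements of $\mathcal U_S$ *unipotent*, and the other irreducible characters of $B_S$ *exceptional*. Corollary 6.2 will identify $\mathcal U_S$ as the set of constituents of $R^S_D\theta$.

We prove both theorems together, by descending induction on the order of the upper index. For $S=D$ they hold by (Q6), with $\mathcal U_D=\{\theta\}$. The induction uses the following consequences.

**Lemma 3.3.** *Assume both theorems for all upper indices of order at least $|S|$, and let $Q\ge S$.*

*(a) The maps $R^S_Q$ and ${}^*R^S_Q$ commute with $\phi\mapsto\phi^\circ$, and with $\phi\mapsto\nu*\phi$ for $E_S$-invariant $\nu\in\widehat D$.*

*(b) If $E_Q=E_S$, then $R^S_Q$ is, up to signs, a bijection from $\mathcal U_Q$ to $\mathcal U_S$. In particular, $l(B_Q)=l(B_S)$.*

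*(c) We have ${}^*R^S_Q(\mathbb Z\mathcal U_S)\subseteq\mathbb Z\mathcal U_Q$. For distinct $E_S$-invariant $\nu\in\widehat D$, the sets $\nu*\mathcal U_S$ are disjoint.*

*(d) We have $|E_Q|\,\|{}^*R^S_Q\phi\|^2\le|E_S|\,\|\phi\|^2$ for all $\phi\in\operatorname{CF}(B_S)$.*

*Proof.* (a) For ${}^*R^S_Q$ this follows from (A3). Now take adjoints.

(b) We have $\overline Q=\overline S$. By (B2) with $\lambda=1$, both $R^Q_{\overline S}$ and $R^S_{\overline S}$ are signed bijections on unipotent characters. The claim follows from transitivity and (B3).

(c) An exceptional character of $B_Q$ has the form $\pm R^Q_{Q'}(\lambda*\psi)$ with $\lambda\ne1$. Here $Q'$ contains the subgroup $Q_\lambda$ formed relative to $S$. The image of this character under $R^S_Q$ is therefore
$$\pm R^S_{Q_\lambda}\big(\lambda*R^{Q_\lambda}_{Q'}\psi\big).$$
By (B1) and (B2), this is orthogonal to $\mathcal U_S$, which proves the first claim. By (a) and (b), the set $\nu*\mathcal U_S$ consists of the characters labelled by $\nu$ in (B2). This proves the second.

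(d) We may assume that $Q>S$, and that (d) holds for larger upper indices. The Cauchy–Schwarz inequality in (3.1) then gives
$$|[\phi,\phi]_S|\le|E_S:E_Q|\,\|\phi\|^2\qquad(\phi\in\operatorname{CF}(B_Q)). \tag{3.2}$$
By (A4), the operator norm of $R^S_Q$ is at most $|E_S:E_Q|^{1/2}$, and the same holds for its adjoint. ∎

**Notation 3.4.** In Sections 4 to 6 we fix $Z<D$, and assume both theorems for all upper indices of order greater than $|Z|$. We put
$$F=E_Z,\qquad X=\operatorname{Irr}(D/Z),\qquad[\ ,\ ]=[\ ,\ ]_Z.$$
Note that (3.2) is already available for $S=Z$ and $Q>Z$.

Let $Q\ge Z$. We call $\phi\in\operatorname{CF}(B_Q)$ *singular* if $d^u\phi=0$ for all $u\in Z$. Equivalently, $\phi(uy)=0$ for all $u\in Z$ and all $p$-regular $y$. Two functions *agree off $Z$* if they have the same image under $d^u$ for all $u\notin Z$.

## 4. Step 1: Induction of singular functions

By (A3), all that is missing for the upper index $Z$ is the effect of $R^Z_Q$ on $\mathcal C_Q$, the analogue of the Green functions. We first leave it arbitrary.

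Let $\gamma_Q:\mathcal C_Q\to\mathcal C_Z$, for $Q>Z$, be any linear maps with $\gamma_{{}^wQ}({}^w\phi)=\gamma_Q(\phi)$ for $w\in F$. By (Q1), we may define ${}^*R_Q:\operatorname{CF}(B_Z)\to\operatorname{CF}(B_Q)$ by
$$d^u({}^*R_Q\chi)=\begin{cases}{}^*R^{Zu}_{Qu}(d^u\chi)&\text{if }u\notin Z,\\ \gamma_Q^*(d^u\chi)&\text{if }u\in Z,\end{cases}$$
where $\gamma_Q^*$ is the adjoint of $\gamma_Q$. Let $R_Q$ be the adjoint of ${}^*R_Q$. For the choice $\gamma=0$, we write $\dot R_Q$ in place of $R_Q$.

The definition shows that $R_Q$ commutes with $\phi\mapsto\nu*\phi$ for $F$-invariant $\nu\in\widehat D$, and that $R_{{}^wQ}({}^w\phi)=R_Q\phi$ for $w\in F$. Transitivity for the upper indices $Zu>Z$ gives
$$\dot R_QR^Q_T=\dot R_T\qquad(Z<Q\le T). \tag{4.1}$$

**Lemma 4.1.** *Let $Q,Q'>Z$, $\phi\in\operatorname{CF}(B_Q)$ and $\phi'\in\operatorname{CF}(B_{Q'})$.*

*(a) For $u\in Z$, we have $d^uR_Q\phi=\gamma_Q(d^u\phi)$. For $u\notin Z$, we have*
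$$|E_{Zu}|\,d^uR_Q\phi=\frac1{|E_Q|}\sum_{w\in F}|E_{({}^wQ)u}|\;R^{Zu}_{({}^wQ)u}\big(d^u({}^w\phi)\big).$$
*In particular, $R_Q\phi$ and $\dot R_Q\phi$ agree off $Z$, and they are equal if $\phi$ is singular.*

*(b) We have*
$$\langle R_Q\phi,R_{Q'}\phi'\rangle-[\phi,\phi']=\sum_{u\in Z}\Big(\langle\gamma_Qd^u\phi,\gamma_{Q'}d^u\phi'\rangle-[d^u\phi,d^u\phi']\Big).$$
*In particular, the Mackey formula holds whenever $\phi$ or $\phi'$ is singular.*

*Proof.* (a) For $u\in Z$, read $R^{Zu}_{Qu}$ as $\gamma_Q$. For $\chi\in\operatorname{CF}(B_Z)$, (Q1) gives
$$\langle R_Q\phi,\chi\rangle=\frac1{|E_Q|}\sum_{u\in D}|E_{Qu}|\,\big\langle R^{Zu}_{Qu}d^u\phi,\ d^u\chi\big\rangle.$$
Average this over the $F$-conjugates of $(Q,\phi)$, and compare with (Q1) for $B_Z$. This gives the formula in (a) for every $u\in D$. For $u\in Z$ it reduces to the first assertion.

(b) For $w,w'\in F$, write $T=({}^wQ)({}^{w'}Q')$. For $u\in D$, put
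$$J_u=\frac1{|E_Q||E_{Q'}|}\sum_{w,w'\in F}|E_{Tu}|\,\big\langle d^u\,{}^*R^{{}^wQ}_T({}^w\phi),\ d^u\,{}^*R^{{}^{w'}Q'}_T({}^{w'}\phi')\big\rangle .$$
By (Q1) and (3.1), we have $\sum_{u\in D}J_u=|F|\,[\phi,\phi']$. For $u\in Z$, we have $J_u=|F|\,[d^u\phi,d^u\phi']$ by (A3).

Now let $u\notin Z$. Insert (a) into $|E_{Zu}|\langle d^uR_Q\phi,d^uR_{Q'}\phi'\rangle$, and apply the Mackey formula for the upper index $Zu$ in the form (3.1). This introduces a sum over $v\in E_{Zu}$, which is absorbed by the substitution $w\mapsto vw$. By (A3), the result is $J_u$.

Summing over $u$ and using (Q1) proves (b). ∎

**Lemma 4.2.** *If $Q>Z$ and $\phi$ is a singular generalised character of $B_Q$, then $\dot R_Q\phi$ is a generalised character.*

*Proof.* Let $\chi\in\operatorname{Irr}(B_Z)$ and $n=\langle\dot R_Q\phi,\chi\rangle$. Then
$$n=\sum_u\big\langle d^u\phi,\ {}^*R^{Zu}_{Qu}d^u\chi\big\rangle,$$
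where $u$ runs over representatives of the $E_Q$-orbits on $D\setminus Z$. The maps ${}^*R^{Zu}_{Qu}$ preserve generalised Brauer characters, by (A1), Lemma 3.3(a) and (Q3). So (Q3) shows that $|D|\,n$ is an algebraic integer. As $|E_Q|$ is prime to $p$, it remains to show that $|E_Q|\,n\in\mathbb Z$.

For $T\ge Z$ and $u\in T$, put $t(T,u)=0$ if $u\in Z$, and otherwise
$$t(T,u)=|E_{QT}|\,\big\langle d^u(\phi|_{QT}),\ {}^*R^T_{QT}\,d^u(\chi|_T)\big\rangle.$$
For $S\ge Z$, put $I_S=\sum_{u\in D}t(Su,u)$. Then $I_Z=|E_Q|\,n$. For $S>Z$, the function $\phi|_{QS}$ is singular, so (Q1), (Q2) and (A3) give
$$I_S=|E_{QS}|\,\big\langle\phi|_{QS},\ {}^*R^S_{QS}(\chi|_S)\big\rangle\in\mathbb Z.$$

Let $u\notin Z$ and $T\ge Zu$. By Weisner's theorem [St, §3.9], the sum of $\mu(Z,S)$ over all $S\ge Z$ with $Su=T$ is zero. Hence $\sum_{S\ge Z}\mu(Z,S)I_S=0$, and so $I_Z\in\mathbb Z$. ∎

## 5. Step 2: The exceptional characters

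Let $\mathcal P$ be the set of pairs $(\lambda,\psi)$ with $1\ne\lambda\in X$ and $\psi\in\mathcal U_{Q_\lambda}$, where $Q_\lambda=C_D(F_\lambda)$ and $F_\lambda$ is the stabiliser of $\lambda$ in $F$. By Lemma 2.1(a), $Q_\lambda>Z$. The function $\lambda*\psi-\psi$ is singular, so Lemma 4.2 provides generalised characters
$$\Delta_{\lambda,\psi}=\dot R_{Q_\lambda}(\lambda*\psi-\psi).$$
They depend only on the $F$-orbit of $(\lambda,\psi)$. By Lemma 4.1(a), they are singular and constant on cosets of $Z$. In particular they have degree zero, and their constituents have $Z$ in their kernels.

We compute their scalar products. Let $Q,Q'>Z$, and let $\psi\in\mathcal U_Q$ and $\psi'\in\mathcal U_{Q'}$. Let $\lambda$ and $\lambda'$ be fixed by $E_Q$ and $E_{Q'}$ respectively. By Lemma 3.3(a) and (c), the term indexed by $w$ in $[\lambda*\psi,\lambda'*\psi']$ vanishes unless ${}^w\lambda=\lambda'$. In particular,
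$$[\psi,\lambda'*\psi']=0\qquad\text{if }\lambda'\ne1. \tag{5.1}$$
Suppose now that $(\lambda,\psi)$ and $(\lambda',\psi')$ lie in $\mathcal P$. If ${}^w\lambda=\lambda'$, then ${}^wQ_\lambda=Q_{\lambda'}$, and the elements $w$ with this property form a single coset of $F_\lambda$. Hence $[\lambda*\psi,\lambda'*\psi']$ is $1$ if the two pairs are $F$-conjugate, and $0$ otherwise.

To each $(\lambda,\psi)\in\mathcal P$ we attach the $F$-orbit of $(Q_\lambda,\psi)$. This partitions $\mathcal P/F$ into *families*. For families $f,g$ represented by $(Q,\psi)$ and $(Q',\psi')$, put $m_{fg}=[\psi,\psi']$. Indexing $\mathcal P/F$ by letters $i,j,\dots$, we obtain from Lemma 4.1(b)
$$\langle\Delta_i,\Delta_j\rangle=\delta_{ij}+m_{fg}\qquad(i\in f,\ j\in g). \tag{5.2}$$
By Lemma 2.1(c), every pair $(Q,\psi)$ with $Q>Z$ closed and $\psi\in\mathcal U_Q$ represents a family. The same lemma, together with (H) and (3.2), gives
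$$|f|\ge\frac{p-1}{|E|}>|E|+2,\qquad |m_{ff}|\le|E|. \tag{5.3}$$

**Proposition 5.1.** *There are pairwise orthogonal $\eta_i\in\pm\operatorname{Irr}(B_Z)$, for $i\in\mathcal P/F$, and generalised characters $\Theta_f$ such that*
$$\Delta_i=\eta_i-\Theta_f\quad(i\in f),\qquad\langle\Theta_f,\eta_j\rangle=0\quad(\text{all }f,j),\qquad\langle\Theta_f,\Theta_g\rangle=m_{fg}.$$

*Proof.* Fix $i_0\in f$. For $i\in f\setminus\{i_0\}$, the generalised character $\Delta_i-\Delta_{i_0}$ has degree $0$ and norm $2$. So it equals $\alpha_i-\beta_i$ with $\alpha_i,\beta_i$ irreducible. Two of these differences have scalar product $1$, so for $i\ne j$ exactly one of $\alpha_i=\alpha_j$ and $\beta_i=\beta_j$ holds. It follows that either all $\alpha_i$ coincide or all $\beta_i$ coincide.

Thus there are distinct irreducible characters, multiplied by a common sign and denoted $\eta_i$ for $i\in f$, such that
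$$\Delta_i-\Delta_j=\eta_i-\eta_j\qquad(i,j\in f).$$
They are uniquely determined, because $|f|\ge3$. Differences from distinct families are orthogonal by (5.2). Two differences of irreducible characters with a common constituent are never orthogonal, so distinct families have no character in common.

Put $\Theta_f=\eta_i-\Delta_i$, which does not depend on $i\in f$. By (5.2), $\Theta_f$ is orthogonal to $\eta_j-\eta_k$ whenever $j,k$ lie in one family $g$. So $a_{fg}=\langle\Theta_f,\eta_j\rangle$ does not depend on $j\in g$. From $\|\Delta_i\|^2=1+m_{ff}$ we get
$$\sum_g|g|\,a_{fg}^2\le\|\Theta_f\|^2=m_{ff}+2a_{ff}\le|E|+2a_{ff}.$$
If $a_{ff}\ne0$, this gives $|f|\,a_{ff}^2\le(|E|+2)\,a_{ff}^2$, contrary to (5.3). So $a_{ff}=0$. Then $|g|\,a_{fg}^2\le|E|$ for all $g$, so $a_{fg}=0$. The last assertion now follows from (5.2). ∎

We define $\mathcal U_Z$ to be the set of characters in $\operatorname{Irr}(B_Z)$ which have $Z$ in their kernel and are not among the $\pm\eta_i$. Thus $\Theta_f\in\mathbb Z\mathcal U_Z$.

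Let $\mathcal S$ be the space of singular functions in $\operatorname{CF}(B_Z)$ which are constant on cosets of $Z$.

**Lemma 5.2.** *The $\Delta_i$ form a basis of $\mathcal S$, and $|\mathcal U_Z|=l(B_Z)$.*

*Proof.* A function $\phi\in\operatorname{CF}(B_Z)$ is constant on cosets of $Z$ if and only if $d^u\phi$ depends only on $uZ$. By (Q1) and Lemma 2.1(b),
$$\dim\mathcal S=\sum_{uZ}l(B_{Zu}),$$
summed over representatives of the $F$-orbits of non-trivial elements of $D/Z$. By Lemma 3.3(b) and (B3), we have $l(B_{Zu})=|\mathcal U_{C_D(E_{Zu})}|$. Since $D/Z$ and $X$ are isomorphic $F$-sets, it follows that $\dim\mathcal S=|\mathcal P/F|$. The $\Delta_i$ lie in $\mathcal S$ and are linearly independent by Proposition 5.1, so they form a basis.

By (Q1) again, the number of characters of $B_Z$ with $Z$ in their kernel is $\dim\mathcal S+l(B_Z)$. This gives the second claim. ∎

## 6. Step 3: The Green functions and the end of the induction

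Let $\mathcal V$ be the complex span of the $\Theta_f$.

**Lemma 6.1.** *Let $Q>Z$ and $\psi\in\mathcal U_Q$. There is a unique $\Theta_{Q,\psi}\in\mathcal V$ which agrees with $\dot R_Q\psi$ off $Z$. It lies in $\mathbb Z\mathcal U_Z$. If $Q$ is closed, it equals $\Theta_f$, where $f$ is the family of $(Q,\psi)$.*

*Proof.* All functions concerned are constant on cosets of $Z$. By Lemma 5.2, two such functions agree off $Z$ if and only if they have the same scalar product with every $\Delta_j$. For $\Theta\in\mathcal V$ and $j\in g$, we have $\langle\Theta,\Delta_j\rangle=-\langle\Theta,\Theta_g\rangle$. This proves uniqueness.

Suppose that $Q$ is closed, and let $j\in g$ be represented by $(\lambda',\psi')$. By Lemma 4.1(b) and (5.1),
$$\langle\dot R_Q\psi,\Delta_j\rangle=[\psi,\lambda'*\psi'-\psi']=-m_{fg}=\langle\Theta_f,\Delta_j\rangle.$$
So $\Theta_f$ has the required property.

In general, $\psi=\pm R^Q_{\overline Q}\overline\psi$ for some $\overline\psi\in\mathcal U_{\overline Q}$, by Lemma 3.3(b). Then $\dot R_Q\psi=\pm\dot R_{\overline Q}\overline\psi$ by (4.1), which reduces us to the closed case. ∎

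*Proof of Theorems 3.1 and 3.2.* By (B3) for $B_Q$, we may define
$$\gamma_Q(\psi^\circ)=\Theta_{Q,\psi}^{\circ}\qquad(Q>Z,\ \psi\in\mathcal U_Q).$$
The uniqueness in Lemma 6.1 shows that these maps are $F$-equivariant. Let $R^Z_Q=R_Q$ be the maps obtained from them in Section 4, and put $R^Z_Z=\mathrm{id}$. No choices have been made, so the construction commutes with conjugation by $E$. Property (A3) holds by definition.

For $\psi\in\mathcal U_Q$, Lemma 4.1(a) gives $R_Q\psi=\Theta_{Q,\psi}$. Indeed, the two functions agree off $Z$, and for $u\in Z$ both have image $\Theta_{Q,\psi}^\circ$ under $d^u$. This proves (B1). It also gives
$$R_{Q_\lambda}(\lambda*\psi)=\Theta_{Q_\lambda,\psi}+\Delta_{\lambda,\psi}=\eta_{\lambda,\psi}\qquad((\lambda,\psi)\in\mathcal P). \tag{6.1}$$

*Transitivity.* Let $Z<Q\le T$ and $\psi\in\mathcal U_T$. The function $R_QR^Q_T\psi$ lies in $\mathcal V$, by (B1) for the upper index $Q$. It agrees with $\dot R_T\psi$ off $Z$, by (4.1). So it equals $R_T\psi$. Applying $d^1$ gives $\gamma_QR^Q_T=\gamma_T$ on $\mathcal C_T$. Together with (4.1) and Lemma 4.1(a), this yields $R_QR^Q_T=R_T$. Thus (A2) holds.

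*The Mackey formula.* If $Q=Z$ or $Q'=Z$, it follows from adjointness and equivariance. Let $Q,Q'>Z$, $\psi\in\mathcal U_Q$ and $\psi'\in\mathcal U_{Q'}$. By Lemma 2.1(c), applied to $\overline{Q'}$, there is $1\ne\lambda\in X$ with stabiliser $E_{Q'}$. By Lemma 3.3(b), transitivity and (6.1), $R_{Q'}(\lambda*\psi')$ is one of the $\pm\eta_j$. So it is orthogonal to $R_Q\psi$. Lemma 4.1(b) and (5.1) now give
$$\langle R_Q\psi,R_{Q'}\psi'\rangle=\langle R_Q\psi,R_{Q'}(\psi'-\lambda*\psi')\rangle=[\psi,\psi'-\lambda*\psi']=[\psi,\psi'].$$
For $u\in Z$ we have $d^u\psi=\psi^\circ$ and $d^u\psi'=\psi'^\circ$. Hence Lemma 4.1(b) shows that
$$\langle\gamma_Q\psi^\circ,\gamma_{Q'}\psi'^\circ\rangle=[\psi^\circ,\psi'^\circ].$$
The $\psi^\circ$ span $\mathcal C_Q$, and the $\psi'^\circ$ span $\mathcal C_{Q'}$. So a further application of Lemma 4.1(b) proves (A4).

*Integrality.* Since $Z\le C_D(F)$ and $D=C_D(F)\times[D,F]$, each character of $Z$ extends to an $F$-invariant character of $D$. Fix one such extension for each character of $Z$. Every $\lambda\in\widehat D$ is then uniquely a product $\nu\lambda'$, where $\nu$ is one of these extensions and $\lambda'\in X$. The characters $\lambda$ and $\lambda'$ have the same stabiliser in $F$.

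Let $Q>Z$. An irreducible character of $B_Q$ has the form $\pm R^Q_T(\lambda*\psi)$ with $\psi\in\mathcal U_T$. Its image under $R_Q$ is
$$\pm R_T(\lambda*\psi)=\pm\,\nu*\big(R_T\psi+\dot R_T(\lambda'*\psi-\psi)\big).$$
This is a generalised character by (B1) and Lemma 4.2, which proves (A1).

*Property (B2).* For $1\ne\lambda\in X$, use (6.1) and Proposition 5.1.

For $\lambda=1$, we need $R^Z_{\overline Z}$ to be a signed bijection from $\mathcal U_{\overline Z}$ to $\mathcal U_Z$. This is clear if $\overline Z=Z$. Otherwise $R^Z_{\overline Z}$ is an isometry by (A4), since $E_{\overline Z}=F$. Every closed subgroup containing $Z$ contains $\overline Z$. So transitivity shows that each $\Theta_f$ lies in the image of $\mathbb Z\mathcal U_{\overline Z}$. A character in $\mathcal U_Z$ outside this image would be orthogonal to all $\Delta_i$. It would then agree with $0$ off $Z$, contrary to (Q4).

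Thus the pairs with $\lambda\in X$ parametrise the characters with $Z$ in their kernel. The map $\chi\mapsto\nu*\chi$ is a bijection from these onto the characters lying over $\nu|_Z$, and it commutes with the maps $R_Q$. This proves (B2).

*Property (B3).* By Lemma 4.1(a), we have $R_Q(\lambda*\psi)^\circ=(R_Q\psi)^\circ$. By (B1), (B2) and (Q3), the $\chi^\circ$ with $\chi\in\mathcal U_Z$ therefore span the group of generalised Brauer characters. By Lemma 5.2, they form a basis.

*Uniqueness.* Consider a second family satisfying (A1)–(A4). By induction, it agrees with ours for upper indices of order greater than $|Z|$. By (A3), its maps $R'_Q$ with upper index $Z$ arise as in Section 4 from some maps $\gamma'_Q$.

For $i\in\mathcal P/F$ represented by $(\lambda,\psi)$, put $x_i=R'_{Q_\lambda}(\lambda*\psi)$. This is a generalised character of norm $1$, by (A1) and (A4). Within a family we have $x_i-x_j=\Delta_i-\Delta_j=\eta_i-\eta_j$. Each family has at least three members, so $x_i=\eta_i$. Applying $d^1$ gives $\gamma'_Q=\gamma_Q$ for closed $Q>Z$. Transitivity and Lemma 3.3(b) give the same for all $Q>Z$. This completes the induction. ∎

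**Corollary 6.2.** *Let $S\le Q\le D$ and $u\in D$.*

*(a) For $\chi\in\mathcal U_S$, we have $d^u\chi=({}^*R^S_{Su}\chi)^\circ$. If $\psi\in\mathcal U_Q$ and $\lambda\in\widehat D$ is fixed by $E_Q$, then*
$$d^uR^S_Q(\lambda*\psi)=\sum_{w\in E_{Su}\backslash E_S/E_Q}{}^w\lambda(u)\,\Big(R^{Su}_{({}^wQ)u}\,{}^*R^{{}^wQ}_{({}^wQ)u}({}^w\psi)\Big)^{\circ}.$$

*(b) We have $R^S_D\theta=\sum_{\chi\in\mathcal U_S}a_\chi\chi$, with non-zero integers $a_\chi$ satisfying $\sum a_\chi^2=|E_S|$.*

*(c) The unipotent characters of $B$ are $p$-rational and form a basic set, of size $l(B)\le|E|$.*

*Proof.* (a) By Lemma 3.3(c), ${}^*R^S_{Su}\chi$ lies in $\mathbb Z\mathcal U_{Su}$, so its constituents have $u$ in their kernels. By (A3), $d^u\chi=d^u({}^*R^S_{Su}\chi)=({}^*R^S_{Su}\chi)^\circ$. The second formula follows from the first and Lemma 4.1(a), after collecting double cosets.

(b) By (B1), $R^S_D\theta$ lies in $\mathbb Z\mathcal U_S$, and by (A4) it has norm $|E_S|$. By Lemma 2.1(b) and (c), we may choose $u$ with $E_{Su}=1$. For $\chi\in\mathcal U_S$, part (a) and (Q4) give ${}^*R^S_{Su}\chi\ne0$. By Lemma 3.3(b), $\mathbb Z\mathcal U_{Su}$ is spanned by $R^{Su}_D\theta$. Hence $\langle\chi,R^S_D\theta\rangle\ne0$.

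(c) By (a), the generalised decomposition numbers of unipotent characters are rational integers. The rest follows from (b) and (B3). ∎

We define the *unipotent system* of $B$ to consist of the lattices $\mathbb Z\mathcal U_Q$ for closed $Q$, their scalar products, the maps $R^S_Q$ between them, and the action of $E$.

**Corollary 6.3.** *Let $B$ and $B'$ be blocks with the same abelian defect group $D$ and the same inertial quotient $E\le\operatorname{Aut}(D)$, satisfying (H). If their unipotent systems are isomorphic, then $B$ and $B'$ are isotypic. The number of isotypy classes of blocks with given $D$ and $E$ is bounded by a function of $|E|$ alone.*

*Proof.* By Lemma 3.3(b) and transitivity, an isomorphism of unipotent systems extends to bijective isometries $\iota:\mathbb Z\mathcal U_S\to\mathbb Z\mathcal U'_S$ for all $S\le D$. These commute with $E$, with the maps $R$, and hence with the maps ${}^*R$. By (B2), we may define isometries $I_S:\mathbb Z\operatorname{Irr}(B_S)\to\mathbb Z\operatorname{Irr}(B'_S)$ by
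$$I_S\big(R^S_{Q_\lambda}(\lambda*\psi)\big)=R'^S_{Q_\lambda}(\lambda*\iota\psi).$$

Let $J_S:\mathcal C_S\to\mathcal C'_S$ send $\psi^\circ$ to $(\iota\psi)^\circ$. Corollary 6.2(a) gives $d^uI_S=J_{Su}d^u$ for all $u$. Thus $I_S$ extends $J_S$, and the $I_S$ commute with all generalised decomposition maps. By (B3), the $J_S$ identify the groups of generalised Brauer characters. So $I_S$ and its inverse preserve class functions with $p$-integral values, as well as class functions vanishing on $p$-singular elements. By [Bro, Proposition 4.1], the $I_S$ are perfect, and so they form an isotypy.

Finally, a closed subgroup $Q$ is determined by $E_Q\le E$. Each $\mathcal U_Q$ has at most $|E|$ elements, and $E$ acts on these sets by permutations. The matrix entries of the maps $R^S_Q$ are integers of absolute value at most $|E|^{1/2}$, by Lemma 3.3(d). So the number of possible unipotent systems is bounded in terms of $|E|$. ∎

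**Remark 6.4.** If $G=N_G(D,B_D)$, ordinary induction satisfies (A1)–(A4), so it equals $R^S_Q$. The unipotent characters then correspond to the irreducible characters of twisted group algebras of the groups $E_S$. Under (H), Broué's isotypy conjecture is thus reduced to showing that every block has the same unipotent system as its Brauer correspondent.

The recently announced proof of Donovan's conjecture [OA] gives finitely many Morita equivalence classes for each fixed $D$. The bound in Corollary 6.3 concerns only isotypies, but it is independent of both $p$ and $D$.

## 7. Step 4: Characters of the trivial source modules

For $S\le D$, let $r(S)$ be the rank of $S$. We use the notation of §2.4.

**Theorem 7.1.** *Let $B$ be a block with abelian defect group $D$ and inertial quotient $E$, where $p>(|E|+1)^2$. Let $U$ be a trivial source $B$-module. Let $\lambda\in\widehat D$, $Q=C_D(E_\lambda)$ and $\psi\in\mathcal U_Q$, so that*
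$$\eta=R^1_Q(\lambda*\psi)\in\pm\operatorname{Irr}(B).$$
*For $S\le D$, put $\xi_S=R^S_{QS}\,{}^*R^Q_{QS}\,\psi\in\mathbb Z\mathcal U_S$. Then*
$$\langle\chi_U,\eta\rangle=\langle\chi_U,\xi_1\rangle-\sum_{\substack{S\le D\\ |\lambda(S)|=p}}\frac{\prod_{i=1}^{r(S)-1}(1-p^i)}{|E_Q:E_{QS}|}\;\langle\chi_{U,S},\xi_S\rangle .$$
*In particular, $\chi_U$ is determined by the unipotent parts of the characters $\chi_{U,S}$, each of which consists of at most $|E|$ integers.*

*Proof.* Put $\psi_S={}^*R^Q_{QS}\psi$. By Corollary 6.2(a) and transitivity, we have $d^u\psi_S=\psi_{Su}^\circ$. Define
$$m(S)=|E_{QS}|\,\big\langle{}^*R^S_{QS}\chi_{U,S}^\circ,\ \psi_S^\circ\big\rangle .$$
By Möbius inversion, there are unique numbers $n_T$, for $T\le D$, such that $m(S)=\sum_{T\ge S}n_T/|T|$ for all $S$.

Let $\nu\in\widehat D$ be fixed by $E_Q$. By (Q1), (A3) and (2.1),
$$|E_{QS}|\,\big\langle\chi_{U,S},\ R^S_{QS}(\nu*\psi_S)\big\rangle=\sum_{u\in D}\overline{\nu(u)}\,m(Su)=\sum_{S\le T\le\ker\nu}n_T. \tag{7.1}$$
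Taking $\nu=1$ gives $|E_{QS}|\langle\chi_{U,S},\xi_S\rangle=\sum_{T\ge S}n_T$. Hence
$$n_T=\sum_{S\ge T}\mu(T,S)\,|E_{QS}|\,\langle\chi_{U,S},\xi_S\rangle.$$
Taking $S=1$ and $\nu=\lambda$ in (7.1), we obtain
$$|E_Q|\,\langle\chi_U,\eta\rangle=\sum_{S\le D}c(S)\,|E_{QS}|\,\langle\chi_{U,S},\xi_S\rangle,\qquad c(S)=\sum_{T\le S\cap\ker\lambda}\mu(T,S).$$

It remains to compute $c(S)$. We have $\mu(T,S)=(-1)^jp^{j(j-1)/2}$ if $S/T$ is elementary abelian of rank $j$, and $\mu(T,S)=0$ otherwise. There are three cases.

- If $\lambda(S)=1$, then $c(S)=1$ for $S=1$, and $c(S)=0$ for $S\ne1$.
- If $|\lambda(S)|>p$, then no quotient $S/T$ in the sum is elementary abelian, so $c(S)=0$.
- If $|\lambda(S)|=p$, put $r=r(S)$. The subgroups $T$ which contribute correspond to the subspaces of an $r$-dimensional $\mathbb F_p$-space containing a given line. By the Gaussian binomial theorem,
$$c(S)=\sum_{i=0}^{r-1}(-1)^{i+1}p^{i(i+1)/2}\binom{r-1}{i}_p=-\prod_{i=1}^{r-1}(1-p^i).$$

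This proves the formula. The last assertion follows from (B2) and Corollary 6.2(b). ∎

**Remark 7.2.** Only subgroups $S$ contained in a vertex of $U$ contribute to the sum. Suppose that $D$ is cyclic, write $D_j$ for its subgroup of order $p^j$, and let $\lambda\ne1$ have kernel $D_{j-1}$. Then $Q=D$ and $\psi=\theta$, and the formula becomes
$$\langle\chi_U,R^1_D(\lambda*\theta)\rangle=\langle\chi_U,R^1_D\theta\rangle-\langle\chi_{U,D_j},R^{D_j}_D\theta\rangle .$$
The first term is a signed count of the non-exceptional constituents of $\chi_U$. The second is computed in the nilpotent block $B_{D_j}$. This is the shape of the result in [KL, Theorem 7.1]. There, for every odd prime, the answer is made explicit through the path of $U$ on the Brauer tree and the endo-permutation module of the source algebra.
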